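\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\def\Z{\mathbb Z}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Hyperbolicity of Free-by-Free Groups is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The combination theorems of Bestvina--Feighn, Mj--Sardar and Halder reduce hyperbolicity to a flaring condition. We prove that this condition is undecidable. More precisely, for a fixed $n$, no algorithm decides whether given automorphisms of $F_n$ define a hyperbolic group $F_n\rtimes F_m$. This remains so for a family of such groups which all embed in one hyperbolic group (see Theorem \ref{main}).

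As applications, hyperbolicity is undecidable for the groups $F_k\rtimes F_2$, for HNN extensions of free groups, and for fundamental groups of finite aspherical $2$-complexes (see Corollary \ref{classes}).
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bestvina and Feighn \cite{BF} showed that a finite graph of hyperbolic groups with quasiisometrically (qi) embedded edge groups has hyperbolic fundamental group as soon as it satisfies a flaring condition. Mj and Sardar \cite{MS} proved the analogous theorem for metric bundles, and Halder \cite{Hal} for trees of metric bundles. In all three settings flaring is also necessary. Halder observes that it is hard to check in examples \cite[Remark 11.5]{Hal}. We ask whether it can be checked at all. The basic case is that of a free fiber over a free base.

\begin{problem}\label{problem}
Is there an algorithm which, given $\phi_1,\dots,\phi_m\in\Aut(F_n)$, decides whether the group
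\[
F_n\rtimes F_m=\langle F_n,t_1,\dots,t_m\mid t_ixt_i^{-1}=\phi_i(x),\ x\in F_n\rangle
\]
is hyperbolic?
\end{problem}

Let us recall what is known. Hyperbolicity of arbitrary finite presentations is undecidable by the Adian--Rabin theorem. That says nothing about the groups above, which are residually finite and have uniformly solvable word problem. Papasoglu \cite{Pa} gave a procedure which stops exactly on the presentations of hyperbolic groups, so the issue is to certify non-hyperbolicity. For $m=1$ the group is non-hyperbolic if and only if $\phi_1$ has a nontrivial periodic conjugacy class \cite{BF,Br}, and hence the answer is yes. Mutanguha \cite{Mu} extended this to ascending HNN extensions of free groups. For $m\ge2$, sufficient conditions for hyperbolicity are due to Bestvina--Feighn--Handel \cite{BFH} and Dowdall--Taylor \cite{DT}.

On the negative side, the Rips construction \cite{Ri} shows that one cannot decide whether given elements of a hyperbolic group generate a hyperbolic subgroup (see \cite{BMS}), but the non-hyperbolic subgroups there are not finitely presented. Italiano, Martelli and Migliorini \cite{IMM} found a non-hyperbolic subgroup of a hyperbolic group with a finite classifying space. Their example does not bear on decidability. To our knowledge Problem \ref{problem} was open for every $m\ge2$, as was its analogue for graphs of free groups. We show that the answer is no.

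\begin{theorem}\label{main}
There are an integer $n$, a hyperbolic group $G$, and an algorithm which assigns to each word $u$ over a finite alphabet a finite list of automorphisms of $F_n$, such that the resulting groups $\Gamma_u=F_n\rtimes F_{m(u)}$ satisfy the following.
\begin{enumerate}
\item Every $\Gamma_u$ embeds in $G$.
\item The set of $u$ for which $\Gamma_u$ is hyperbolic is not recursive.
\end{enumerate}
\end{theorem}

In particular, flaring is undecidable even when the group is promised to contain no Baumslag--Solitar subgroup.

\begin{cor}\label{classes}
Hyperbolicity is undecidable in each of the following classes.
\begin{enumerate}
\item Groups $F_k\rtimes F_2$, given by $k$ and two automorphisms of $F_k$.
\item HNN extensions, with one stable letter, of finitely generated free groups over finitely generated subgroups.
\item Fundamental groups of finite aspherical $2$-complexes.
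\item Subgroups of the fixed hyperbolic group $G$, given by generators together with a finite presentation on those generators.
\end{enumerate}
\end{cor}

We do not settle Myasnikov's analogous question for automatic groups \cite[(H5)]{BMyS}.

Theorem \ref{main} follows from two results about a lattice in a right-angled building. Let $p\ge6$ be even and $r\ge2$. Let $W=W(p,r)$ be generated by groups $G_s\cong\Z/r$, $s\in\Z/p$, subject only to $[G_s,G_{s+1}]=1$. Let $W_0$ be the kernel of $W\to\prod_sG_s$.

\begin{theorem}\label{bundle}
The group $W_0$ acts on a finitely generated free group $F$ in such a way that the following hold.
\begin{enumerate}
\item If $H\le W_0$ is quasiconvex, then $F\rtimes H$ is hyperbolic. This includes $H=W_0$.
\item If $H\le W_0$ is free of finite rank at least $2$ and $F\rtimes H$ is hyperbolic, then $H$ is quasiconvex.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{machine}
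For every Turing machine there are an integer $r$ and an algorithm which assigns to each input $u$ a finite free basis of a subgroup $H_u\le W_0\le W(100,r)$ of rank at least $2$, such that $H_u$ is quasiconvex if and only if the machine halts on $u$.
\end{theorem}

\begin{remark}
We take one idea from \cite{Hal} and its predecessors. It is to prove hyperbolicity by flowing a fiber geodesic along the base and showing that it flares. The complex of Section \ref{sec-flow} loosely resembles the flow space of a subset of a fiber \cite[Subsection 6.1]{Hal}, obtained by pushing the subset from level to level for as long as it survives. Our levels are the configurations of a Turing machine.

There are further debts. Section \ref{sec-bundle} uses a ping-pong argument of the kind known for right-angled Artin subgroups of mapping class groups and of $\mathrm{Out}(F_n)$ \cite{Ko,Ta}. Twisting along a loop would leave that loop fixed by the commuting generators, which prevents flaring. We slide along a spanning tree instead. Section \ref{sec-embed} uses separability in the manner of Wise \cite{Wi} and Haglund \cite{Hag}. The long words of Section \ref{sec-flow} are Rips noise \cite{Ri}, which is used in \cite{BDR,DR} to distort free subgroups. Dani and Riley \cite{DR} suggest emulating machines in hyperbolic groups, and Kazachkov \cite{Ka} has recently found free subgroups of right-angled Artin groups with undecidable membership problem.
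\end{remark}

\noindent{\bf Outline of the proof and of the paper.}

(0) Section \ref{sec-prelim} recalls the flaring criterion and proves a lemma on polygonal complexes.

(1) Section \ref{sec-bundle} constructs a bundle of graphs over $W$ and proves Theorem \ref{bundle}.

(2) Section \ref{sec-embed} shows that the fundamental groups of our polygonal complexes virtually qi embed in $W$.

(3) Section \ref{sec-flow} runs a Turing machine inside such a complex.

(4) Section \ref{sec-proof} proves Theorems \ref{machine} and \ref{main}, and Section \ref{sec-app} proves Corollary \ref{classes}.

\section{Preliminaries}\label{sec-prelim}

We refer to \cite{BH} for hyperbolic and CAT$(-1)$ spaces. Recall that a finitely generated subgroup of a hyperbolic group is quasiconvex if and only if it is qi embedded.

\subsection{Metric bundles and flaring}
Let $F$ be a nonabelian free group of finite rank with word length $|\cdot|$, and let a finitely generated group $H$ act on $F$. Generate $F\rtimes H$ by the generators of $F$ and of $H$. Its Cayley graph is a metric graph bundle over that of $H$ \cite{MS}. The fiber over $h$ is $Fh$, with fiber distance
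\[
d^f(xh,x'h)=|h^{-1}x^{-1}x'h|.
\]
A \emph{$k$-qi lift} of a geodesic $(h_i)$ of $H$ is a $k$-quasigeodesic $(g_i)$ with $g_i\in Fh_i$. For each $x\in F$, the sequence $(xh_i)$ is a $1$-qi lift.

\begin{defn}
The bundle satisfies the \emph{flaring condition} if for each $k\ge1$ there are $\lambda>1$ and $N,M\in\mathbb N$ with the following property. If $(g_i)$ and $(g_i')$ are $k$-qi lifts of a geodesic $h_{-N},\dots,h_N$ and $d^f(g_0,g_0')\ge M$, then
\[
\max\{d^f(g_{-N},g'_{-N}),\,d^f(g_N,g'_N)\}\ge\lambda\, d^f(g_0,g_0').
\]
\end{defn}

We need only the one-vertex case of the combination theorem of \cite{Hal}.

\begin{theorem}[{\cite[Theorem 4.3, Proposition 5.8]{MS}}]\label{comb}
Suppose $H$ is hyperbolic. Then $F\rtimes H$ is hyperbolic if and only if the flaring condition holds.
\end{theorem}

\subsection{Polygonal complexes}
\begin{defn}
A \emph{$p$-complex} is a $2$-complex with the following structure.
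\begin{enumerate}
\item Each vertex has a \emph{type} in $\Z/p$. Each edge is directed from a vertex of some type $i$ to one of type $i+1$, and is said to have type $i$.
\item Each $2$-cell, or \emph{polygon}, is attached along a directed cycle of length $p$.
\item No two polygons have two consecutive edges in common.
\end{enumerate}
A type-preserving combinatorial map $Y\to Z$ of $p$-complexes is \emph{full} if it is an immersion on $1$-skeleta, and every edge path of $Y$ which maps to more than $p/2$ consecutive edges of a polygon of $Z$ runs along a polygon of $Y$.
\end{defn}

The vertex links of a $p$-complex are simple bipartite graphs. Thus regular right-angled hyperbolic $p$-gons make it locally CAT$(-1)$, and cutting each polygon into $p$ squares makes it a nonpositively curved square complex.

\begin{lemma}\label{full}
Let $Y\to Z$ be full, with $Y$ connected and $Z$ simply connected. Then distances between vertices, measured in the $1$-skeleta, are decreased by a factor of at most $2$.
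\end{lemma}

\begin{proof}
Let $\alpha$ be the image of a geodesic of $Y^{(1)}$, and let $\beta$ be a geodesic of $Z^{(1)}$ with the same endpoints. Neither path backtracks or contains more than $p/2$ consecutive edges of a polygon. For $\alpha$ this follows from fullness.

Take a reduced disc diagram for $\alpha\beta^{-1}$. By (3), its interior arcs have length one, so it is a $C(6)$ diagram. By \cite[Theorem 9.4]{MW}, it is a vertex, a single cell or a ladder, or else it has at least three spurs or shells. Here a shell is a cell which has a boundary arc, its outer path, whose complement consists of at most three interior arcs. An outer path thus has at least $p-3$ edges. When $p=6$ we use instead the $C(4)$--$T(4)$ case of the same theorem, available since links have girth at least $4$, which gives at least $p-2$ edges. Either way an outer path has more than $p/2$ edges.

Hence each spur tip is an endpoint of $\alpha$, and each outer path has an endpoint of $\alpha$ in its interior. There are therefore at most two spurs or shells, and the diagram is a vertex, a cell, or a ladder with sides $\alpha$ and $\beta$. Each cell has at most two interior edges and at most $p/2$ edges on each side, so it has at least $p/2-2$ on each side. Edges in no cell lie on both sides. For $p\ge8$ we get $|\alpha|\le2|\beta|$.
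\end{proof}

\noindent{\bf Convention.} \emph{Lemma \ref{full} is asserted, and $p$-complexes are used, only for $p\ge8$.}

Full maps lift to full maps of universal covers. So a full map of connected $p$-complexes is $\pi_1$-injective, and if both are compact, it induces a qi embedding of fundamental groups.

\subsection{The building}
Let $\Delta$ be the complex whose polygons are the elements $w\in W$, whose edges of type $i$ are the cosets $wG_i$, and whose vertices of type $i$ are the cosets $wG_{i-1}G_i$. This is Bourdon's building \cite{Bou}. It is simply connected, its links are complete bipartite, and $W$ acts on it properly and cocompactly. In particular $W$ is hyperbolic.

Put $\lk(s)=\{s-1,s+1\}$ and $\st(s)=\lk(s)\cup\{s\}$. We use the Cayley graph of $W$ for the generating set $\bigcup_sG_s\setminus\{1\}$, and say that a step by an element of $G_s$ has \emph{letter} $s$. On a geodesic, two steps with the same letter $s$ are separated by a step with letter outside $\st(s)$, since otherwise two steps could be merged.

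\section{Hyperbolicity of a bundle over the building}\label{sec-bundle}

\subsection{Construction of the bundle}
A \emph{state} is an element $\sigma=(\sigma_s)\in\prod_sG_s$. We regard its coordinates as integers in $[0,r-1]$. For each state we define a graph $\Theta_\sigma$ on the vertex set
\[
\Omega=\Z/16\times\Z/q,
\]
where the prime $q$ is chosen below. The first coordinate of a vertex is its \emph{layer}.

For $t\in\Z/p$, $j\in\Z/16$ and $a\in\Z/q$ take an edge $e(t,j,a)$, called a \emph{$t$-edge}, with initial end in layer $j$ and terminal end in layer $j+1$. For fixed $t$ and $j$, the $q$ initial ends form a \emph{family}, and so do the $q$ terminal ends. Number the families by distinct positive integers $c(f)$. For a family $f$ of ends of $t$-edges, let $S(f)$ be the set of $s\notin\st(t)$ having the same parity as the layer of $f$, and put
\[
o_f(\sigma)=c(f)\sum_{s\in S(f)}\sigma_s.
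\]
Fix an integer $B$ larger than $r$, than every $c(f)$, and than $\sum_fo_f(\sigma)$ for every $\sigma$. Let $q>2B$ be prime.

In $\Theta_\sigma$, the end of $e(t,j,a)$ in the family $f$ is attached to the vertex of its layer with second coordinate $a+o_f(\sigma)$. The one exception is that for terminal ends with $j=0$ we add $B$. Following $t$-edges once around the layers then shifts the second coordinate by an integer strictly between $0$ and $2B$. So the $t$-edges form a single cycle through all of $\Omega$.

Finally, delete the edges $e(t,0,0)$. Now the $t$-edges form a spanning tree $T_t$ of $\Theta_\sigma$, for every $t$ and every $\sigma$.

Suppose $\sigma$ and $\sigma'$ differ exactly in the coordinate $s$. On passing from $\sigma$ to $\sigma'$, an end in the family $f$ moves within its layer by $\sigma_s'-\sigma_s$ times its \emph{speed}, where the speed is $c(f)$ if $s\in S(f)$ and $0$ otherwise. If $t\in\st(s)$, then $T_t$ does not move. If $t\notin\st(s)$, then each $t$-edge has exactly one moving end.

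Define $\psi\colon\Theta_\sigma\to\Theta_{\sigma'}$ to be the identity on $T_s$, and to send each other edge $e$ to $\tau e\tau'$, where $\tau$ and $\tau'$ are the paths in $T_s$ joining the old and new positions of the ends of $e$. We regard $\psi$ as a map of fundamental groupoids with object set $\Omega$. These maps satisfy two relations.
\begin{itemize}
\item Two successive changes of $\sigma_s$ compose to the direct change, because $T_s$ is a tree. In particular $\psi$ is an isomorphism.
\item Changes of $\sigma_s$ and $\sigma_{s+1}$ commute. Indeed, both fix $T_s$ and $T_{s+1}$, they move ends in layers of opposite parity, and the position of an end depends only on coordinates having the parity of its layer.
\end{itemize}

These are the defining relations of $W$. Let $\sigma(w)$ be the image of $w\in W$ in $\prod_sG_s$. Composing along any path from $1$ to $w$ gives a well-defined isomorphism $\psi_w$ from the groupoid of $\Theta_0$ to that of $\Theta_{\sigma(w)}$. Fix a base point in $\Omega$ and put $F=\pi_1(\Theta_0)$. Then $W_0$ acts on $F$, and we form $F\rtimes W_0$ with $w^{-1}xw=\psi_w(x)$.

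\subsection{Flowing a loop along a geodesic}
Fix $1\ne x\in F$. For $w\in W$, let $\|x\|_w$ be the length of the reduced loop $\psi_w(x)$, and let $n_t(w)$ be the number of its $t$-edges. If $w$ and $w'$ are adjacent, then
\begin{equation}\label{lip}
\|x\|_{w'}\le|\Omega|\,\|x\|_w.
\end{equation}
No constant below depends on $x$.

\begin{lemma}\label{step}
If $w$ and $w'$ are joined by a step with letter $s$, then $n_t(w')=n_t(w)$ for $t\ne s$, and
\[
\max\{n_s(w),n_s(w')\}\ge2\sum_{t\notin\st(s)}n_t(w).
\]
\end{lemma}

\begin{proof}
\emph{Claim.} Let $\epsilon$ be a moving end. Let $\epsilon'$ be another end, or a fixed vertex regarded as having speed $0$. Then in one of the two states their distance in $T_s$ is at least $8$.

Suppose not. The tree $T_s$ lies in the cycle of $s$-edges. In each state the path from $\epsilon$ to $\epsilon'$ has a signed length $k$ with $|k|<8$, and $k$ is congruent modulo $16$ to the difference of the layers. So $k$ is the same in both states. Moving $k$ steps along the cycle from a given layer shifts the second coordinate by a constant, which is also the same in both states. Hence $\epsilon$ and $\epsilon'$ move by the same amount modulo $q$. By the choice of $q$ they have the same speed, so they lie in the same family. Then $k=0$. But distinct ends of one family are attached to distinct vertices. This proves the claim.

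Write $\psi_w(x)=\tau_0e_1\tau_1\cdots e_l\tau_l$, where the $\tau_i$ are reduced, possibly trivial, paths in $T_s$ and the $e_i$ are edges outside $T_s$. For $0<i<l$ the two ends adjacent to $\tau_i$ are distinct, since the loop is reduced. Therefore the reduced form of $\psi_{w'}(x)$ is $\tau_0'e_1\tau_1'\cdots e_l\tau_l'$, where $\tau_i'$ joins the new positions of the same ends, or of an end and the base point. This gives the first assertion.

If $e_i$ is a $t$-edge with $t\notin\st(s)$, then it has a moving end. By the claim, the path $\tau_j$ adjacent to that end satisfies $|\tau_j|+|\tau_j'|\ge8$. Each $\tau_j$ is counted at most twice. So $n_s(w)+n_s(w')\ge4\sum_{t\notin\st(s)}n_t(w)$.
\end{proof}

Let $(w_i)$ be a geodesic in $W$. Its step $i$ goes from $w_{i-1}$ to $w_i$, has letter $s_i$, and has \emph{weight}
\[
M_i=\max\{n_{s_i}(w_{i-1}),n_{s_i}(w_i)\}.
\]
It \emph{points forward} if the maximum is attained at $w_i$, and \emph{backward} if it is attained at $w_{i-1}$.

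\begin{lemma}\label{chain}
Suppose step $i$ points forward and $M_i>0$. Let $j>i$ be the first step with $s_j\notin\lk(s_i)$. Then step $j$ points forward and $M_j\ge2M_i$.
\end{lemma}

\begin{proof}
Since the path is geodesic, $s_j\notin\st(s_i)$. Both $n_{s_i}$ and $n_{s_j}$ are constant on $w_i,\dots,w_{j-1}$. Lemma \ref{step} at step $j$ gives $M_j\ge2M_i$. At step $i$ it gives $n_{s_j}(w_{j-1})\le M_i/2$. So $M_j$ is attained at $w_j$.
\end{proof}

\begin{lemma}\label{start}
Put $c=1/(2p|\Omega|)$. For every $k$, one of the steps $k+1$, $k+2$ has weight at least $c\|x\|_{w_k}$.
\end{lemma}

\begin{proof}
Write $L=\|x\|_{w_k}$ and $n_t=n_t(w_k)$. Choose $t$ with $n_t\ge L/p$. Since $T_t$ is a tree, $L-n_t\ge1$ and
\[
L\le(L-n_t+1)|\Omega|\le2(L-n_t)|\Omega|.
\]
Thus there is $t'\ne t$ such that both $n_t$ and $n_{t'}$ are at least $cL$.

The set $\lk(t)\cap\lk(t')$ has at most one element, and consecutive letters differ. So the first $i>k$ with $s_i$ outside this set is at most $k+2$. The counts $n_t$ and $n_{t'}$ are unchanged up to $w_{i-1}$. Say $s_i\notin\lk(t)$. If $s_i=t$, then $M_i\ge n_t$ by definition. Otherwise $M_i\ge2n_t$ by Lemma \ref{step}.
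\end{proof}

\begin{prop}\label{growth}
Given $A\ge1$ there is $J_{\ref{growth}}=J_{\ref{growth}}(A)$ such that the following holds. If $J\ge J_{\ref{growth}}$ and $w_{-J},\dots,w_J$ is a geodesic in $W$, then $\|x\|_{w_i}\ge A\|x\|_{w_0}$ for some $i$.
\end{prop}

\begin{proof}
Choose $k$ with $2^kc^2\ge A$. Put $K=2k+2$, $J_{\ref{growth}}=kK+2$ and $L=\|x\|_{w_0}$. It suffices to find a step of weight at least $AL$.

By Lemma \ref{start}, a step within distance $2$ of $w_0$ has weight at least $cL$. After reversing the geodesic if necessary, it points forward. Starting there, apply Lemma \ref{chain} repeatedly.

{\bf Case 1.} The first $k$ applications each advance by at most $K$ steps. Then we reach weight at least $2^kcL\ge AL$.

{\bf Case 2.} After fewer than $k$ such applications we reach a step $i$ followed by $K$ steps with letters in $\lk(s_i)$. Along these steps $n_{s_i}$ is constant, so $\|x\|_{w_{i+k}}\ge M_i\ge cL$. By Lemma \ref{start}, step $i+k+1$ or step $i+k+2$ has weight at least $c^2L$. The $K$ letters alternate between $s_i-1$ and $s_i+1$, and neither lies in the link of the other. So Lemma \ref{chain}, or its mirror image, applies $k$ times, moving one step each time. We reach weight at least $2^kc^2L\ge AL$.
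\end{proof}

\subsection{Proof of Theorem \ref{bundle}}
For $h\in W_0$, the numbers $\|x\|_h$ and $|h^{-1}xh|$ agree up to a uniform factor.

(1) Let $h_{-N},\dots,h_N$ be a geodesic in $H$. It is a uniform quasigeodesic in $W$. So each subsegment lies within a uniform Hausdorff distance $R$ of a geodesic of $W$ with the same endpoints.

Apply Proposition \ref{growth} with $A=2|\Omega|^{2R}$, and use \eqref{lip}. We obtain a uniform $J'$ such that whenever $|i|\le N-J'$, there is $i'$ with $|i'-i|\le J'$ and $\|x\|_{h_{i'}}\ge2\|x\|_{h_i}$. Iterate this from $i=0$. The lengths strictly increase, so we eventually reach $|i|>N-J'$, and this takes at least $N/J'-1$ iterations. By \eqref{lip} there is a uniform $c'>0$ with
\[
\max_\pm|h_{\pm N}^{-1}xh_{\pm N}|\ge c'\,2^{N/J'}|h_0^{-1}xh_0|.
\]
Fix $N$ with $c'2^{N/J'}\ge3$.

Let $(g_i)$ and $(g_i')$ be $k$-qi lifts, with $g_0=yh_0$ and $g_0'=y'h_0$. The distance from $g_i$ to $yh_i$ is bounded in terms of $k$ and $N$. Hence so is their fiber distance, say by $b$. The same holds for $g_i'$ and $y'h_i$. Taking $x=y^{-1}y'$ gives
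\[
\max_\pm d^f(g_{\pm N},g'_{\pm N})\ge3d^f(g_0,g_0')-2b.
\]
So flaring holds with $\lambda=2$ and $M>2b$. By Theorem \ref{comb}, $F\rtimes H$ is hyperbolic.

(2) Let $\lambda,N,M$ be flaring constants for $k=1$ and a free basis of $H$, as given by Theorem \ref{comb}. Fix $x\in F$ with $|x|\ge M$. Let $h\in H$ be cyclically reduced. Let $(h_i)$ be its axis, with $h_0=1$, and put $a_j=|h_{jN}^{-1}xh_{jN}|$.

Whenever $a_j\ge M$ we have $\max\{a_{j-1},a_{j+1}\}\ge\lambda a_j$. By induction $a_j\ge\lambda^{|j|}a_0$ in one of the two directions. So $\max_\pm|h^{\mp1}xh^{\pm1}|$ is at least a uniform multiple of $\lambda^{|h|_H/N}$. By \eqref{lip} it is at most a uniform multiple of $|\Omega|^{|h|_W}$. Hence $|h|_H$ is bounded by a uniform affine function of $|h|_W$. Every element of $H$ lies within distance $1$ of a cyclically reduced one. So $H$ is qi embedded.\qed

\section{Embedding polygonal complexes in the building}\label{sec-embed}

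\begin{prop}\label{embed}
Let $X$ be a compact connected $p$-complex. For some $r$, a finite index subgroup of $\pi_1(X)$ admits an injective homomorphism to $W_0\le W(p,r)$ which is a qi embedding.
\end{prop}

\begin{proof}
For $i\in\Z/p$, form a graph whose vertices are the edges of $X$ of types $i-1$ and $i+1$, and whose edges are the polygons. Each polygon joins its two sides of these types. The components of this graph are the \emph{$i$-tracks}.

An $i$-track maps to $X$ as follows. An edge of type $i-1$ goes to its terminal vertex, an edge of type $i+1$ to its initial vertex, and a polygon to its side of type $i$. This map is an immersion, because no two polygons share two consecutive edges.

{\bf Step 1: a finite cover.} Given an $i$-track $T$, add a pendant edge at each vertex for every edge of type $i$ at its image that is not already hit there. Call the result $T^+$. The map $T^+\to X$ is an immersion and all edges of $T^+$ have one type, so it is full. By Lemma \ref{full}, $\pi_1(T)$ is quasiconvex and $T^+$ embeds in the corresponding cover of $X$.

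The group $\pi_1(X)$ is hyperbolic and acts geometrically on a CAT$(0)$ square complex. So its quasiconvex subgroups are separable \cite[Theorem 1.1, Corollary 1.3]{Ag}. By Scott's criterion \cite[Lemma 1.4]{Sc}, $T^+$ embeds in a finite cover. Let $X'$ be a finite regular cover of $X$ factoring through all of these. Every elevation of every $T^+$ embeds in $X'$. Therefore in $X'$:
\begin{enumerate}
\item[(a)] every track embeds;
\item[(b)] if $d,e,f$ is a directed path with types $i-1,i,i+1$, and $d$ and $f$ belong to the same $i$-track, then this path runs along a polygon.
\end{enumerate}
For (b), note that otherwise $e$ would be a pendant edge whose free end lies on the track.

{\bf Step 2: the map.} Choose $r$ so large that the $i$-tracks of $X'$ can be coloured by distinct elements of $G_i$. An edge $e$ of type $i$ belongs to an $(i-1)$-track and an $(i+1)$-track, with colours $a^-(e)\in G_{i-1}$ and $a^+(e)\in G_{i+1}$. Put $\theta(e)=a^-(e)a^+(e)^{-1}$.

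If the $i$-track of a polygon has colour $a_i$, then its side $e_i$ satisfies $\theta(e_i)=(a_{i-1}a_i)(a_ia_{i+1})^{-1}$. The product around the polygon is trivial. So $\theta$ defines a homomorphism $\pi_1(X')\to W$. It also defines an equivariant function $g$ from the vertices of the universal cover $\widetilde X$ to $W$, with $g(v')=g(v)\theta(e)$ for each edge $e$ from $v$ to $v'$.

Let $v$ have type $i$, let $e$ start at $v$, and let $\Pi$ be a polygon at $v$ with colours $(a_j)$. Set
\[
v\mapsto g(v)G_{i-1}G_i,\qquad e\mapsto g(v)a^-(e)G_i=g(v')a^+(e)G_i,\qquad \Pi\mapsto g(v)a_{i-1}a_i.
\]
The last expression does not depend on the vertex $v$ of $\Pi$. We obtain an equivariant map $\widetilde X\to\Delta$. By (a) it is an immersion on $1$-skeleta.

{\bf Step 3: fullness.} Let $d,e,f$ be a directed path, where $e$ has type $i$ and starts at $v$. The polygon of $\Delta$ containing the images of $d$ and $e$ is $g(v)a^-(e)a^+(d)$. The one containing the images of $e$ and $f$ is $g(v)a^-(e)a^-(f)$. If they coincide, then $a^+(d)=a^-(f)$, so by (b) the path runs along a polygon of $\widetilde X$. For a longer path, the polygons given by consecutive triples share two consecutive edges and hence agree.

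Thus the map is full. By Lemma \ref{full} it is injective on vertices and is a qi embedding. So $\pi_1(X')\to W$ is an injective qi embedding. Restrict it to the preimage of $W_0$.
\end{proof}

\section{The flow space of a computation}\label{sec-flow}

In this section $p=100$. Fix a deterministic Turing machine. We may assume that its tape is one-sided, and that its head starts at square $1$ and never moves to the left of it.

\begin{prop}\label{flow}
There is a compact connected $p$-complex $X$, and an algorithm assigning to each input $u$ a finite connected graph $Y_0$ of rank at least $2$ with a based map $Y_0\to X$, such that the following hold.
\begin{enumerate}
\item The homomorphism $\pi_1(Y_0)\to\pi_1(X)$ is injective.
\item It is a qi embedding if and only if the machine halts on $u$.
\end{enumerate}
\end{prop}

\subsection{Live cells}
Put $\ell=|u|+3$. For $k\ge0$, \emph{row $k$} consists of the \emph{cells} $(k,j)$ with $0\le j\le\ell+k$. Each cell carries a \emph{symbol} from a finite alphabet. The first and last cells carry a left and a right marker, which occur nowhere else. Any other cell records the content of square $j$ at time $k$, together with the state of the machine if the head is there. After halting, the configuration is kept frozen.

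The \emph{window} of $(k+1,j)$ consists of the cells $(k,j')$ with $|j'-j|\le2$. The symbols in the window, read relative to $j$, determine the symbol of $(k+1,j)$. The \emph{foot} of $(k+1,j)$ is $(k,j)$, except that the foot of the last cell of the row is $(k,j-2)$.

Declare all cells of row $0$ to be \emph{alive}. A cell of a later row is alive if every cell of its window is alive and none records the halting state.

\begin{lemma}\label{die}
If the machine does not halt on $u$, then all cells are alive. If it halts, then only finitely many are.
\end{lemma}

\begin{proof}
The first statement is clear. Suppose the machine halts at time $k_0$ on square $j_0$. By induction, $(k,j)$ is not alive if $k>k_0$ and $|j-j_0|\le2(k-k_0)$. This covers all of row $k$ once $2(k-k_0)\ge\ell+k$.
\end{proof}

A \emph{block} is an ordered pair $\beta=(z,z')$ of live cells $z=(k+1,j)$ and $z'=(k+1,j')$ with $|j-j'|\le1$. Its window is the union of their windows, an interval of at least $2$ and at most $6$ cells. Its \emph{pattern} consists of $j'-j$ and the symbols of its window, read relative to $j$.

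The pattern determines the symbols of $z$ and $z'$, the relative positions of their feet, and the patterns of $(z,z)$ and $(z',z')$. Let $\mathcal P$ be the finite set of patterns of all blocks for all inputs.

\begin{lemma}\label{read}
Suppose $P\in\mathcal P$ can be read, relative to $j$, on live cells of row $k$. Then there is a block with pattern $P$ and first cell $(k+1,j)$.
\end{lemma}

\begin{proof}
If the window of $P$ is cut short on one side, then it ends there with a marker. So row $k$ ends at the corresponding place. Hence the two required cells exist, and the union of their windows is exactly the set of cells on which $P$ was read. No pattern records the halting state, so both cells are alive.
\end{proof}

\subsection{Construction of the complexes}
We construct a complex $Y$, depending on $u$, whose edges carry labels. The complex $X$ will record the labels only. Let $D$ be a large integer, independent of $u$, and put $I=\{1,\dots,D\}^2$.

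{\bf Vertices.} The vertices of $Y$ are the triples $(k,j,i)$, where $(k,j)$ is alive, $i\in\Z/p$ and $k+j+i$ is even. Such a vertex has type $i$ and lies \emph{over} the cell $(k,j)$. To \emph{join} one cell to another means to add an edge from each vertex over the first to the vertex of the next type over the second. In every case below the parities allow this.

{\bf Horizontal edges.} Let $z,z'$ be an ordered pair of adjacent live cells in one row, and let $\iota\in I$. Join $z$ to $z'$. The label consists of the two symbols, the direction (left or right), and the \emph{index} $\iota$.

{\bf Vertical edges.} Let $\beta=(z,z')$ be a block with pattern $P$. Let $a=0$ if $z=z'$, and let $a$ range over $\{1,\dots,D\}$ otherwise. Join the foot of $z$ to $z$ by edges $U_{\beta,a}$, labelled $(\uparrow,P,a)$. Join $z'$ to its foot by edges $V_{\beta,a}$, labelled $(\downarrow,P,a)$. For $\beta=(z,z)$ we write $U_z$ and $V_z$.

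An edge of $Y$ is determined by its label and its initial vertex, and also by its label and its terminal vertex.

{\bf Arches.} The \emph{arches} of a block $(z,z)$ are the directed paths $U_zV_z$. The arches of a block $\beta=(z,z')$ with $z\ne z'$ are the directed paths
\[
U_{\beta,a}\,e\,V_{\beta,a},\qquad U_{\beta,a}V_z,\qquad U_{z'}V_{\beta,a},
\]
where $e$ is a horizontal edge from $z$ to $z'$ whose index has first coordinate $a$. The \emph{shape} of an arch is its sequence of labels together with its initial type. The shape determines the pattern of the block. Let $\mathcal S$ be the finite set of shapes arising from all inputs.

{\bf Polygons.} We close each arch to a cycle of length $p$ by a walk in the window of its block. This walk goes from the last cell of the arch to the first. Its length must be $p-2$ or $p-3$, which has the right parity.

For each shape fix such a walk as follows. Until six steps remain, sweep across the window, turning only at its ends. The target is then at even distance at most $4$, and we use the last six steps to reach it. The sweep has period at most $10$. Hence
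\begin{equation}\label{sweep}
\text{any $16$ consecutive steps of the walk visit every cell of the window.}
\end{equation}

It remains to choose the indices along the walks. There is $C$, independent of $D$, such that $|\mathcal S|\le CD^2$ and each vertical label occurs in at most $CD$ shapes. Take $D>2C$ with $(D^2-2CD)^2>CD^2$. We can then greedily assign distinct pairs $(\iota_0,\iota_1)\in I^2$ to the shapes, so that two shapes with a common vertical label differ in both coordinates. Realize the walk of a shape by horizontal edges, using index $\iota_0$ on edges of even type and $\iota_1$ on edges of odd type. Attach a polygon to $Y$ along each arch followed by its walk.

{\bf The complex $X$.} It has one vertex of each type, one edge of each type for every possible label, and one polygon for each shape. The labels define a map $Y\to X$, which is an immersion on $1$-skeleta. Let $Y_k\subseteq Y$ be the subcomplex spanned by rows $0,\dots,k$. The graph $Y_0$ is connected and has rank at least $2$. We base it at $(0,0,0)$. Both $Y_0$ and its map to $X$ are computable from $u$.

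\subsection{Properties of the flow space}
\begin{lemma}\label{isfull}
The complexes $X$ and $Y$ are $p$-complexes, and $Y\to X$ is full.
\end{lemma}

\begin{proof}
We check that two consecutive edges of a polygon of $X$ determine its shape.
\begin{itemize}
\item If both are horizontal, they lie in the walk and determine $(\iota_0,\iota_1)$.
\item If they are a $\downarrow$-edge followed by a horizontal edge, or a horizontal edge followed by an $\uparrow$-edge, then the horizontal edge lies in the walk. We know a vertical label and one of $\iota_0,\iota_1$, and these determine the shape.
\item Otherwise both lie in the arch, and by inspection they determine it.
\end{itemize}
So $X$ is a $p$-complex. So is $Y$, since its $1$-skeleton immerses in that of $X$ and its polygons have distinct boundaries.

Suppose a path in $Y$ maps to more than $50$ consecutive edges of a polygon $\Pi$ of $X$. Then a subpath maps to $16$ consecutive edges of the walk of $\Pi$. This subpath is horizontal, so it lies in one row. By \eqref{sweep}, its labels show that the pattern of $\Pi$ is read on live cells of that row. By Lemma \ref{read} the corresponding block exists. So $Y$ has a polygon over $\Pi$ containing the subpath. Since the map is an immersion, the whole path runs along this polygon.
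\end{proof}

\begin{lemma}\label{collapse}
The inclusion $Y_0\to Y$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
We collapse $Y_{k+1}$ onto $Y_k$. Each horizontal edge of row $k+1$ lies in exactly one polygon of $Y_{k+1}$, so collapse these polygons. Now each $U_{\beta,a}$ or $V_{\beta,a}$ between the two rows with $a\ne0$ lies in exactly one polygon, and we collapse those. Each vertex of row $k+1$ is left with one edge $U_z$, one edge $V_z$ and one polygon. These collapse as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
Part (1) follows from Lemmata \ref{full}, \ref{isfull} and \ref{collapse}. If the machine halts, then $Y$ is compact by Lemma \ref{die}, and Lemma \ref{full} gives a qi embedding.

Suppose the machine does not halt. In each row $k$ choose a loop $\gamma_k$ made of two horizontal edges with the same endpoints. At either vertex of $\gamma_k$, its two directions lie in the same part of the bipartite link, so they are at distance at least $\pi$. Thus $\gamma_k$ is a closed local geodesic of the locally CAT$(-1)$ space $Y$. Disjoint closed local geodesics in such a space are not freely homotopic. So the $\gamma_k$ represent infinitely many conjugacy classes of $\pi_1(Y)=\pi_1(Y_0)$.

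Their translation lengths in $\pi_1(X)$ are bounded, since each has two edges. If $\pi_1(Y_0)$ were qi embedded, their translation lengths in $\pi_1(Y_0)$ would be bounded too. But a finitely generated free group has only finitely many conjugacy classes of bounded translation length.
\end{proof}

\section{Proofs of Theorems \ref{machine} and \ref{main}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{machine}]
Let $X$ be given by Proposition \ref{flow}. By Proposition \ref{embed} there are a finite index subgroup $Q\le\pi_1(X)$ and an injective qi embedding $\theta\colon Q\to W_0$. Put $H_u=\theta(\pi_1(Y_0)\cap Q)$. This is free of finite rank at least $2$. It is quasiconvex exactly when $\pi_1(Y_0)$ is qi embedded in $\pi_1(X)$, that is, exactly when the machine halts on $u$.

The complex $X$, the finite cover corresponding to $Q$, and the map $\theta$ are fixed finite data. Pulling the cover back to $Y_0$ and choosing a spanning tree of the based component computes a basis of $H_u$.
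\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{machine} to a machine whose halting set is not recursive. Let $W_0$ act on $F=F_n$ as in Theorem \ref{bundle}. Put $G=F\rtimes W_0$ and $\Gamma_u=F\rtimes H_u\le G$. The action is fixed, so the automorphisms induced by the basis of $H_u$ are computable from $u$. By Theorem \ref{bundle}, $G$ is hyperbolic, and $\Gamma_u$ is hyperbolic if and only if $H_u$ is quasiconvex. This happens if and only if the machine halts on $u$.
\end{proof}

\section{Applications}\label{sec-app}

\begin{proof}[Proof of Corollary \ref{classes}]
Write $\Gamma=\Gamma_u=F\rtimes H$, where $H$ has rank $m\ge2$ and its basis acts by $\phi_1,\dots,\phi_m$.

(1) Identify $H$ with a normal subgroup of index $m-1$ in $F_2$, and put $\Gamma'=\Gamma*_HF_2$. Killing $F$ defines a retraction $\Gamma'\to F_2$. Its kernel acts on the Bass--Serre tree with trivial edge stabilizers, and the quotient is a star with $m-1$ edges. So the kernel is the free product of the conjugates of $F$ by coset representatives of $H$ in $F_2$. Thus $\Gamma'=F_{n(m-1)}\rtimes F_2$, and the two automorphisms are computable.

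Suppose $\Gamma$ is hyperbolic. Then $H$ is quasiconvex in $\Gamma$, being a retract. It is also malnormal. Indeed, if $1\ne x\in F$ and $1\ne h\in H\cap xHx^{-1}$, then $h$ commutes with $x$ and $\langle h,x\rangle\cong\Z^2$. An amalgam of hyperbolic groups over a subgroup which is quasiconvex in both and malnormal in one is hyperbolic \cite{BF,KM}. So $\Gamma'$ is hyperbolic.

Conversely, suppose $\Gamma'$ is hyperbolic. Then $H$ is quasiconvex in $\Gamma'$, having finite index in a retract. The vertex groups of a splitting of a hyperbolic group over quasiconvex subgroups are quasiconvex \cite[Proposition 1.2]{Bow}. So $\Gamma$ is hyperbolic.

(2) Let $F'$ be the free product of $F$ with the free group on $x_1,\dots,x_m,y_1,\dots,y_m$. The subgroups $x_iFx_i^{-1}$ generate their free product, and so do the subgroups $y_iFy_i^{-1}$. Form the HNN extension of $F'$ with relations
\[
t\,x_ifx_i^{-1}\,t^{-1}=y_i\phi_i(f)y_i^{-1}\qquad(f\in F,\ 1\le i\le m).
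\]
Replacing the generator $y_i$ by $t_i=y_i^{-1}tx_i$ shows that this group is $\Gamma*F_{m+1}$. It is hyperbolic if and only if $\Gamma$ is.

(3) The standard presentation complex of $\Gamma$ is the total space of a graph of graphs with $\pi_1$-injective attaching maps. So it is aspherical.

(4) The proof of Theorem \ref{main} computes generators of $\Gamma_u$ in $G$, together with a finite presentation on them.
\end{proof}

\begin{thebibliography}{BMyS}
\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[BMS]{BMS} G. Baumslag, C. F. Miller III and H. Short, \emph{Unsolvable problems about small cancellation and word hyperbolic groups}, Bull. London Math. Soc. 26 (1994).
\bibitem[BMyS]{BMyS} G. Baumslag, A. G. Myasnikov and V. Shpilrain, \emph{Open problems in combinatorial group theory}, online list.
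\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992).
\bibitem[BFH]{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997).
\bibitem[Bou]{Bou} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).
\bibitem[Bow]{Bow} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).
\bibitem[BDR]{BDR} N. Brady, W. Dison and T. Riley, \emph{Hyperbolic hydra}, Groups Geom. Dyn. 7 (2013).
\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Br]{Br} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000).
\bibitem[DR]{DR} P. Dani and T. Riley, \emph{Fractional distortion in hyperbolic groups}, arXiv:2403.08645.
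\bibitem[DT]{DT} S. Dowdall and S. J. Taylor, \emph{Hyperbolic extensions of free groups}, Geom. Topol. 22 (2018).
\bibitem[Hag]{Hag} F. Haglund, \emph{Commensurability and separability of quasiconvex subgroups}, Algebr. Geom. Topol. 6 (2006).
\bibitem[Hal]{Hal} R. Halder, \emph{A combination theorem for trees of metric bundles}, arXiv:2206.14692.
\bibitem[IMM]{IMM} G. Italiano, B. Martelli and M. Migliorini, \emph{Hyperbolic $5$-manifolds that fiber over $S^1$}, Invent. Math. 231 (2023).
\bibitem[Ka]{Ka} I. Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, arXiv:2611.37215.
\bibitem[KM]{KM} O. Kharlampovich and A. Myasnikov, \emph{Hyperbolic groups and free constructions}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem[Ko]{Ko} T. Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. 22 (2012).
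\bibitem[MW]{MW} J. P. McCammond and D. T. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002).
\bibitem[MS]{MS} M. Mj and P. Sardar, \emph{A combination theorem for metric bundles}, Geom. Funct. Anal. 22 (2012).
\bibitem[Mu]{Mu} J. P. Mutanguha, \emph{The dynamics and geometry of free group endomorphisms}, Adv. Math. 384 (2021).
\bibitem[Pa]{Pa} P. Papasoglu, \emph{An algorithm detecting hyperbolic groups}, in Geometric and computational perspectives on infinite groups, Amer. Math. Soc., 1996.
\bibitem[Ri]{Ri} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).
\bibitem[Sc]{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).
\bibitem[Ta]{Ta} S. J. Taylor, \emph{Right-angled Artin groups and $\mathrm{Out}(F_n)$ I: quasi-isometric embeddings}, Groups Geom. Dyn. 9 (2015).
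\bibitem[Wi]{Wi} D. T. Wise, \emph{The residual finiteness of negatively curved polygons of finite groups}, Invent. Math. 149 (2002).
\end{thebibliography}
\end{document}
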